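# Closed contraction groups characterise rank one algebraic groups among boundary-transitive groups on trees

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $T$ be a locally finite tree with all degrees at least 3. Let $G\le \mathrm{Aut}(T)$ be closed, non-compact and transitive on $\partial T$. By Burger–Mozes [BM], $G$ has a smallest non-trivial closed normal subgroup $G^{(\infty)}$, which is topologically simple and cocompact. For $g\in G$ put
$$\mathrm{con}(g)=\{u\in G : g^nug^{-n}\to1\}.$$
Contraction groups are closed in algebraic groups over local fields. They are not closed in $\mathrm{Aut}(T)$, nor in irreducible complete Kac–Moody groups of indefinite type [BRR]. The problem is whether closedness characterises the algebraic groups.

To my knowledge, the best previous results are the following.

* Caprace–De Medts [CDM] proved this when $\mathrm{con}(g)$ is closed and torsion-free, and when an end stabiliser is metabelian.
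* Caprace–Grüninger [CG] proved it when $\mathrm{con}(g)$ is abelian.

In positive characteristic these results do not even cover $\mathrm{SU}_3$. We remove all additional hypotheses.

**Theorem.** *The following are equivalent.*

1. *$\mathrm{con}(g)$ is closed for some hyperbolic $g\in G$.*
2. *$G^{(\infty)}$ is isomorphic to $\mathbf G(k)$ modulo its centre, where $\mathbf G$ is a simply connected, absolutely simple group of rank one over a non-Archimedean local field $k$, and $T$ is its Bruhat–Tits tree.*

The implication (2)⇒(1) is standard, since the contraction groups are then unipotent radicals. For the converse we assume nothing about nilpotency, solubility or the primes involved.

We also settle a problem posed in [CDM, §3]. A closed subgroup of $\mathrm{Aut}(T)$ is *boundary-Moufang* if it has a conjugacy class of closed subgroups $U_\xi$, for $\xi\in\partial T$, each fixing $\xi$ and sharply transitive on the other ends.

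**Corollary.** *If $G$ is boundary-Moufang, then the pointwise stabiliser of a line in $\langle U_\xi:\xi\in\partial T\rangle$ is infinite.*

We do not decide whether every boundary-Moufang group has closed contraction groups.

**Method.** The guiding idea comes from [CG, Lemmas 3.4, 3.6, 4.3]: linearise the Moufang structure modulo the filtration given by the tree, deduce that the Hua maps are quadratic, and extract a field. In [CG] this is done on finite layers of an abelian root group. We do it to all orders, on a central subgroup $Z$ of an arbitrary root group. Sections 3–6 prove a linear bound on the logarithmic size of congruence quotients. Sections 7–9 produce a local field acting on $Z$. Section 10 shows that the linearised displacements span a finite-dimensional representation.

## 2. Set-up and quoted results

Assume (1), and replace $G$ by $G^{(\infty)}$. The following facts are in [CDM, §§2–3]. The group $G$ is compactly generated, type-preserving and 2-transitive on $\partial T$, and it still satisfies (1).

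Fix a line $(\omega_i)_{i\in\mathbb Z}$ with ends $o$ (for $i\to+\infty$) and $\infty$. Then $H=G_{o,\infty}=H_0\rtimes\langle t\rangle$, where $H_0$ fixes the line and $t\omega_i=\omega_{i+2}$. Put $U=\mathrm{con}(t)$ and $U^-=\mathrm{con}(t^{-1})$. The group $U$ is sharply transitive on $\partial T\setminus\{\infty\}$, and $P=G_\infty=H\ltimes U$. The set $UHU^-\cong U\times H\times U^-$ is open in $G$.

Write $h\cdot u=huh^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. Let $U_i$ be the stabiliser of $\omega_i$ in $U$, and $U_i^-$ that of $\omega_{-i}$ in $U^-$. Put $v(u)=\sup\{i:u\in U_i\}$, and likewise on $U^-$. Subquotients $A$ of $U$ carry the induced filtration $A_i$. Real subscripts are rounded down, and $C$ denotes constants that may change.

For $1\ne x\in U$, a unique element $\mu_x\in U^-xU^-$ swaps $o$ and $\infty$. It depends continuously on $x$ and reflects the line about $\omega_{v(x)}$. The elements $\mu_x^{-1}\mu_y$ generate a dense subgroup of $H$ (see also [DW]). We take $t$ to be one of them.

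Let $G_N$ be the pointwise stabiliser of the ball $B(\omega_0,N)$. Let $V_N$ be the core of $U_N$ in $U_0$. Let $H(k)$ be the pointwise stabiliser of the $k$-neighbourhood of the line, so that
$$u^{-1}(h\cdot u)\in U_{i+k}\qquad(u\in U_i,\ h\in H(k)).$$
Since $U$ is closed, $t$ has arbitrarily small tidy subgroups [BW, Theorem 3.32]. Their intersections with $H_0$ are $t$-invariant, so $H(k)$ is open in $H$. This gives the following periodicity property.

**(P)** For each $k$ there is $r_k\geq1$ such that $t^{r_k}$ is central in $H/H(k)$ and is inverted, modulo $H(k)$, by every element swapping $o$ and $\infty$.

We write $r\rightsquigarrow\infty$ when $r\to\infty$ and $r$ is eventually divisible by every positive integer.

We use three results of Glöckner–Willis on totally disconnected locally compact contraction groups.

**(C1)** Such a group is the direct product of a torsion group of finite exponent and finitely many torsion-free $p$-adic Lie groups. Series of closed $t$-stable subgroups have bounded length. The torsion composition factors are restricted powers of finite simple groups, with the shift [GW1].

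**(C2)** A compact subgroup $W$ with $t\cdot W\le W$ is open in $\bigcup_jt^{-j}\cdot W$, which is closed [GW1, Proposition 3.1].

**(C3)** A contraction group with an open pro-$p$ subgroup is nilpotent [GW2]. By Sylow decomposition, the same holds if it has an open pronilpotent subgroup.

By [CDM, Theorem B], the Theorem holds when $U$ is torsion-free. We therefore assume that the torsion factor $U_{\rm tor}$ is non-trivial.

## 3. The structure of $U$

A *chief factor* is a quotient $B/B'$ of closed normal subgroups of $P$ contained in $U$, with no such subgroup strictly between them.

Every chief factor $A$ has a compact open subgroup $W$ that is normalised by $H_0U$ and satisfies $t\cdot W\le W$. The argument is that of [GW1, §4]. The $U_0$-cores of the $A_{2n}$ are open and have trivial intersection, so infinitely many of them are not contained in $A_{2n+2}$. Conjugating by $t^{-n}$ and passing to a limit shows that the $U$-core $W$ of $A_0$ is non-trivial. It is open by (C2). We call the finite group $t^j\cdot W/t^{j+1}\cdot W$ the $j$-th *layer* of $A$.

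Fix a chief series. Let $F$ be the kernel of the action of $U$ on all its layers. Then $F$ is normal in $P$, and it is nilpotent by (C3). In particular, $F$ centralises every chief factor. Fix $k\ge1$ such that $H_1:=H(k)$ acts trivially on all these layers. Then
$$[U,H_1]\le F. \tag{3.1}$$

**Lemma 3.1.** *$\log[U_0:V_N]$ is bounded by a polynomial in $N$.*

*Proof.* It suffices to treat the factors in (C1) separately. In a $p$-adic factor with compact open subgroup $W$, the group $t^j\cdot W$ contains the normal subgroup generated by the $e^j$-th powers, for some fixed $e$. This subgroup has index $\exp O(j)$. So we may assume that $U$ is torsion.

Let $D$ be the kernel of $U$ on the layers of index at most $0$. It is open and normal. The quotient $D/F$ is compact, since otherwise contracting a divergent sequence into a compact shell would produce a non-trivial element of $\bigcap_j t^j\cdot D/F=1$.

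Let $K\le U$ be the pointwise stabiliser of the 2-neighbourhood of $[\omega_0,\infty)$, and put $K_j=t^j\cdot K$. These groups are compact and open, and $K_{j+1}\trianglelefteq K_j$. Choose $m$ with $K_m\le D\le K_{-m}F$.

We now use an argument of Wielandt. For $i\le -m$, the group $K_{-m}$ is subnormal in $K_{-m}(F\cap K_i)$. By Fitting's theorem, applied along a subnormal series, the two groups have the same pronilpotent residual. Hence the residual of $D\cap K_i$ lies in $K_{-m}$. It is normal in $K_i$ and contains the residual of $K_m$. So the latter has compact normal closure $R'$ in $U$.

By (C2) and (C3), $R=\bigcup t^{-j}\cdot R'$ is closed and $U/R$ is nilpotent. The image of $R\cap U_0$ in $U_0/V_N$ has order $\exp O(N)$. As $U/R$ has bounded class and exponent, subgroups of $U_0/V_N$ with $O(N)$ generators have order $\exp(N^{O(1)})$.

Choose $g_1,\dots,g_s\in U_0/V_N$, with $s=O(N)$, generating a group transitive on $U_0/U_N$. An element $u\in U_0/V_N$ is determined by the isomorphism type of $\langle u,g_1,\dots,g_s\rangle$ with its marked generators and point stabiliser. There are $\exp O(\log^3n)$ groups of order at most $n$ [Py], and each has $\exp O(\log^2n)$ subgroups. The bound follows. ∎

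**Lemma 3.2.** *$U$ has a non-trivial finite normal subgroup.*

*Proof.* Let $A$ be a torsion chief factor, with $W$ as above. The first term of a composition series of $A$ is a restricted power of a finite simple group $S$.

If $S$ has order $p$, then $O_p(W)\neq1$ is open by (C2), so $A$ is elementary abelian by (C3). Otherwise $S$ is a non-abelian simple subnormal subgroup. Distinct such subgroups commute, and all $U$-conjugates of $S$ embed in the same layer. So they generate a finite group.

Now let $Z\le U_{\rm tor}$ be a minimal closed normal subgroup of $P$. We may assume that $Z$ is a non-central elementary abelian $p$-group. Let $B$ be a minimal closed $P$-invariant subgroup of $U/C_U(Z)$. Then $C_Z(B)=0$.

Suppose that $B$ is non-abelian, with $S$ as above. The groups $t^j\cdot S$ commute, so only finitely many of them act non-trivially on a given layer of $Z$. Equivalently, $S$ acts non-trivially on only finitely many layers. Since $S$ is generated by $p'$-elements, $[Z,S]$ is finite. Its finitely many $U$-conjugates generate the required subgroup.

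Suppose that $B$ is an elementary abelian $\ell$-group. Then $\ell\ne p$, by (C3) applied to $Z\rtimes B$. Let $\mathcal K$ be the finite, $U$-invariant set of kernels of $B$ on the simple constituents of layer $0$ of $Z$. By coprime action, each $B'\in\mathcal K$ has index $\ell$, and $C_Z(B')\neq0$. If $B'$ has non-zero fixed vectors in layer $j$, then $t^{-j}\cdot B'\in\mathcal K$. This happens for only finitely many $j$, because a proper open subgroup is not periodic under $t$. Hence $\sum_{B'\in\mathcal K}C_Z(B')$ is finite, non-zero and normal in $U$. ∎

## 4. The group $H_1$ has no fixed points on $U$

The next lemma is a quantitative form of [CG, Lemma 4.5].

**Lemma 4.1.** *$\log[G_0:G_N]\le C\log[U_0:V_{CN}]$ for $N\ge1$.*

*Proof.* The edge stabiliser $U_1H_0U_0^-$ has finite index in $G_0$, and $U\cap G_N\ge t^{-N}\cdot V_{3N}$. It remains to bound the image of $H_0$.

Choose a finite set $\Phi\subset U\cup U^-$ that contains representatives of $U_0/U_2$ and satisfies $t\in\langle\Phi\rangle$. Every vertex of $B(\omega_0,N)$ is $\gamma\omega_0$ or $\gamma\omega_1$ for a word $\gamma$ of length $O(N)$ in $\Phi$. So an element of $H_0$ that commutes with $\Phi$ modulo $G_{CN}$ lies in $G_N$. Counting the possible conjugates of $\Phi$ modulo $G_{CN}$ gives the bound. ∎

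**Proposition 4.2.** *$H_0$ is infinite.*

This also holds for torsion-free $U$, by [CDM, Theorem B].

*Proof.* Suppose that $H_0$ is finite. By Lemma 3.2 there is a finite group $1\ne S\le U_0$ that is normal in $H_0U$. Put $S_j=t^j\cdot S$, and fix $1\ne z\in S$.

*Step 1: there is a polynomial $\psi$ such that two ends are $G_N$-equivalent whenever their rays from $\omega_0$ agree for $\psi(N)$ steps.*

Call $i\geq0$ *full* if $(G_N\cap U_i)U_{i+1}=U_i$. The index $[U_i:G_N\cap U_i]$ is non-increasing in $i$, and it drops by a definite factor at each non-full $i$. By Lemma 3.1 there are four consecutive full levels of polynomially bounded size. We may take them so large that the corresponding $U_i$ centralise all $S_{-j}$ with $j\ge0$.

Let $i$ be one of these levels, and let $z_j=t^{-j}\cdot z$ with $v(z_j)<0$. The group $G_N\cap U_i$ fixes $z_j\omega_i$ and is transitive on its neighbours away from $\omega_0$. This vertex is at distance $i-2v(z)+4j$ from $\omega_0$. Since $G_0$ is transitive on spheres and normalises $G_N$, the same holds at every vertex beyond a polynomial distance. Step 1 follows by compactness.

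*Step 2: there is $C\geq4$ such that $S_{2k}\not\le S_0S_2\cdots S_{2k-2}U_{Ck}$ for all $k\ge1$.*

If the inclusion holds, then $t^2$ maps the right-hand side into itself, so it contains every $S_{2j}$ with $j\ge0$. Its index over $U_{Ck}$ is then at least $2^{(Ck-v(z))/4}$. That index is also at most $|S|^k$, which is impossible for large $C$.

*Step 3.* Put $S(\gamma\omega_0,\gamma\infty)=\gamma\cdot S$ for $\gamma\in G$. The group $S(y,\xi)$ is well defined and depends only on the horosphere about $\xi$ through $y$. Say that the vertices of $U\omega_i$ have level $i$.

Let $N=Ck$, with $C$ as in Step 2. Choose $n>k$, polynomially bounded in $k$, with $2n\ge\psi(N)$, and put $L=2n+N$. Choose $2^k$ ends $\xi_i\in U_0o$ whose lines from $\infty$ separate pairwise at levels in $\{0,2,\dots,2k-2\}$. Put $S^i=S(\omega_{-2n},\xi_i)\le G_0$.

Suppose that an end $\eta$ separates from $\xi_i$ at level $2d$, where $0\le d\le k$. Then $S^i=S(y,\xi_i)$ for the vertex $y$ of level $2n+4d$ on $(\infty,\eta)$. By Step 1, applied at $y$, the groups $S^i$ and $S(y,\infty)=S_{n+2d}$ induce the same permutation group on $B(y,N)$.

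Take $\eta$ separating from $\xi_i$ at level $2k$, and let $\eta_L$ be its vertex of level $L$. By the previous paragraph, every $S^j$ with $j\ne i$ preserves the set $S_nS_{n+2}\cdots S_{n+2k-2}\,\eta_L$. By Step 2, $S^i$ does not.

So the $S^i$ generate a strictly increasing chain of $2^k$ subgroups of $G_0/G_L$. As $L$ is polynomially bounded in $k$, this contradicts Lemmas 3.1 and 4.1. ∎

*Proof of the Corollary.* Suppose that the line stabiliser is finite. Then the closure of $\langle U_\xi\rangle$ has a discrete two-point stabiliser $H$. We have $U_\infty\le\mathrm{con}(t)\le HU_\infty$ by [CDM, §2], and $\mathrm{con}(t)\cap H=1$. So $\mathrm{con}(t)=U_\infty$ is closed, contradicting Proposition 4.2. ∎

**Proposition 4.3.** *$C_U(H_1)=1$. Moreover, if $u^{-1}(h\cdot u)\in U_{i+C}$ for all $h\in H_1$, then $u\in U_i$.*

*Proof.* Suppose that $U^*=C_U(H_1)\ne1$. This group is closed and $t$-stable, and the fixed set of $H_1$ in $\partial T$ is $X=U^*o\cup\{\infty\}$. By symmetry, $C_G(H_1)$ is 2-transitive on $X$. It is non-compact and acts properly on the convex hull of $X$, from which we delete the vertices of degree 2.

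Since $H_1$ is open in $H$, the induced group has a discrete two-point stabiliser. As in the preceding proof, its contraction group is the closed image of $U^*$. This contradicts Proposition 4.2.

The second assertion follows from compactness of $U_0\setminus U_2$ and conjugation by $t$. ∎

## 5. Active chief factors

Call a chief factor *active* if $H_1$ acts non-trivially on it.

**Lemma 5.1.** *An active chief factor $A$ is centralised by $U$.*

*Write $A$ additively. Let $L\le H_1$ be a closed normal subgroup of $H$ acting non-trivially on $A$, with augmentation ideal $J$. Write $J^rV$ for the closed span of the corresponding products. Then:*

*(a) $A_{i+C}\le JA_i\le A_{i+1}$, and $Ja\subset A_{i+C}$ implies $a\in A_i$. If $A$ is torsion, then $L$ does not act through a locally finite group.*

*(b) For each $D$ there is $C$ with the following property. Every compact $H_0$-invariant subgroup $V\ne0$ with $J^Dt^{\pm1}V\le V$ satisfies $A_{j+C}\le V\le A_j$ for some $j$.*

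*(c) There is a rate $c>0$ such that $A_{i+cr+C}\le J^rA_i\le A_{i+cr-C}$, and $J^ra\subset A_{i+cr+C}$ implies $a\in A_i$.*

*Proof.* By (3.1), $A$ meets the image of $F$, so it lies in the centre of that image. Hence the actions of $U$ and $H_1$ on $A$ commute. By minimality, $JA=A$ and $C_A(L)=0$.

(a) Some $m$ satisfies $A_0\le JA_{-m}+A_2$. Translating by $t$ and iterating gives $A_0\le JA_{-m}$. The second assertion follows by compactness.

By the second assertion, a finitely generated subgroup that surjects onto $L/(L\cap H(C+1))$ has no non-zero fixed vector. It acts as a pro-$p$ group, so it has infinite image if $A$ is torsion.

*Centrality.* An open subgroup of $U$ acts trivially on the finite group $A_0/JA_0$, hence on every $J^rA_0/J^{r+1}A_0$. By (a), an element of $U$ that is trivial on $A_0$ is trivial on $A$. So $A\rtimes U/C_U(A)$ is locally pro-$p$, and therefore nilpotent. Thus $C_A(U)=A$. In particular $A$ is topologically irreducible under $H$.

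(b) After translating, assume that $V\le A_0$ and $V\not\le A_2$. Irreducibility and compactness of $A_0\setminus A_2$ give $R$, independent of $V$, with
$$A_0\le\sum_{|j|\le R}t^jV+JA_0.$$
Iterating removes the term $JA_0$. Hence $J^{DR}A_0\le V$.

(c) Apply (b), with $D=2$, to $J^rA_0$. The resulting indices satisfy $j_{r+s}=j_r+j_s+O(1)$, so $j_r=cr+O(1)$. For the last assertion, apply (b) to $\{a:J^ra\subset A_0\}$ and use the first assertion. ∎

From now on, $J$ refers to $L=H_1$ unless stated otherwise. For an $H_0$-invariant subgroup $E$ of $U$ or $U^-$, let $E^{(1)}$ be the closed subgroup generated by all $e^{-1}(h\cdot e)$ with $e\in E$ and $h\in H_1$. Put $E^{(r+1)}=(E^{(r)})^{(1)}$.

**Lemma 5.2.** *For each $D$ there are $m,i\ge1$ with the following property. If $E\le U$ is compact, open and $H_0$-invariant, and $(t^{\pm1}\cdot E)^{(D)}\le E$, then $t^{il}\cdot E^{(m)}\le E^{(m+l)}$ for all $l\ge1$.*

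*Proof.* It suffices to treat $l=1$. We descend a chief series. Work in a quotient of $U$ whose lowest chief factor is $A$, and suppose that $E'=E^{(m)}$ satisfies $t^i\cdot E'\le AE'^{(1)}$. Note that $E'$ inherits the hypothesis on $E$.

If $A$ is inactive, then $t^i\cdot E'^{(1)}\le E'^{(2)}$, and we are done.

Suppose that $A$ is active, hence central. Lemma 5.1(b) gives $A_{j+C}\le E'\cap A\le A_j$. Write an element of $t^i\cdot E'$ as $ae$ with $a\in A$ and $e\in E'^{(1)}$. Taking $Di$ commutators with $H_1$ shows that $J^{Di}a\subset E'\cap A$. So $a\in A_{j-C'}$, with $C'$ independent of $E$. By induction on $l$,
$$t^{il}\cdot E'\le A_{j-C'+l-1}E'^{(l)}.$$
For a bounded value of $l$, the first factor lies in $JA_{j+C}\le E'^{(1)}$. Replace $i$ by $il$. ∎

## 6. Linear growth

**Proposition 6.1.** *$U_{CN}\le V_N$ for all $N\geq1$. Hence $\log[G_0:G_N]\le C_0N$ for some constant $C_0$.*

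*Proof.* The second assertion follows from the first and Lemma 4.1. For the first, ascend a chief series passing through $F$. Let $B'<B$ be consecutive terms, and assume that $B'_{CN}\le V_N$ for all $N$. We prove the same for $B$.

**Case 1: $B/B'$ is active.** Put $M=CN$. The group $\Lambda=F_0H_1$ is normal in $H_0U_0$. It centralises the layers used to define $F$, so it acts nilpotently on $U_0/V_N$.

Put $Y_s=B'_0V_N$ for $s\le0$, and $Y_{s+1}=[Y_s,\Lambda]V_N$ for $s\geq0$. Since $|Y_0/V_N|=\exp O(N)$, we have $Y_m=V_N$ for some $m=O(N)$. Define
$$\Phi_s=\{u\in B_M:[u,U_j]\le Y_{s+j}\text{ for all }j\ge0\}.$$
Then $\Phi_{-M}=B_M$, because $B/B'$ is central. Also $\Phi_m\le V_N$.

Let $u\in\Phi_s$, $h\in H_1$ and $x\in U_j$. Since $h\cdot x\in xU_{j+1}$,
$$[h\cdot u,x]\equiv[h\cdot u,h\cdot x]\equiv[u,x]\pmod{Y_{s+j+1}}.$$
Thus $\Phi_s^{(1)}\le\Phi_{s+1}$, and so $B_M^{(M+m)}\le V_N$. By Lemma 5.1(a), $B_{C'N}\le B_M^{(M+m)}B'_M\le V_N$.

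**Case 2: $B/B'$ is inactive.** Call a family of sets indexed by $i$ *small* if, for some $0<\delta<1$, its $i$-th member has valuation at least $-(1-\delta)i$ for all large $i$. By the induction hypothesis, a small family in $B'$ lies in a small family of subgroups of $B'$ normalised by $H_0U_{-i}$. Congruences below are modulo such families.

We must show that $\{x^{-1}ux:u\in B_0,\ x\in U_{-i}\}$ is small. All estimates below are uniform in $u\in B_0$.

For $x\in F_{-i}$ put $y(x)=[u,x]\in B'$. Since $h\cdot u\in uB'_0$ for $h\in H_1$,
$$y(xx')=y(x)\,(x\cdot y(x')),\qquad h\cdot y(x)\equiv y(h\cdot x).$$

We claim that $y(X_{-i})$ is small for every term $X\le F$ of the series. Assume this for the next lower term $X'$. If $A=X/X'$ is inactive, then $h\cdot y(x)\equiv y(x)$, and Proposition 4.3 proves the claim.

Suppose that $A$ is active, with rate $c$. We descend through the terms $W\le B'$ of the series, showing that $y(X_{-i})$ lies in $W$ modulo a small family. Suppose that this holds for $W$, and let $\bar A$ be the top chief factor of $W$. Then $y$ induces $H_1$-homomorphisms
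$$\varphi_i:A_{-i}\to\bar A/\bar A_{-(1-\delta)i},$$
compatible under restriction and reduction. Their values have valuation at least $-i+k_i$, where $0\le k_i\to\infty$, because $t$ contracts $B_0$. We need their images to be small. There are three possibilities.

* *$\bar A$ is inactive.* Then $\varphi_i$ vanishes on $JA_{-i}\ge A_{-i+C}$, which suffices.

* *$\bar A$ has rate $\bar c<c$.* Take $r=\lfloor\delta i/c\rfloor$. Then $J^r\varphi_i(A_{-i})$ has valuation at least $-i+cr-C$. By Lemma 5.1(c), $\varphi_i(A_{-i})$ has valuation at least $-i+(c-\bar c)r-C$.

* *$\bar A$ has rate $\bar c\ge c$.* Take $n\gg i$, and put $i_r=n-cr+C$, so that $J^rA_{-n}\le A_{-i_r}$. Let $\Psi_r\le\bar A$ be the preimage of $\varphi_{i_r}(J^rA_{-n})$. Then $\Psi_{r+1}\le J\Psi_r+\bar A_{-(1-\delta)i_r}$. Unrolling this recursion and applying Lemma 5.1(c) once to each term gives
$$\Psi_r\le\bar A_{-i_r+\min(k_n,\,\delta i_r)-C}.$$
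Choose $n$ with $k_n\ge i$, and then $r$ with $J^rA_{-n}\ge A_{-i}$ and $i_r=i+O(1)$.

This proves the claim. Finally, let $x\in U_{-i}$ and $w=x^{-1}ux$. By (3.1), $h\cdot x\in F_{-i}x$ for $h\in H_1$. The claim gives $h\cdot w\equiv w$, and Proposition 4.3 shows that these elements $w$ form a small family. ∎

## 7. Linearisation

Fix a minimal closed normal subgroup $Z$ of $P$ inside $U_{\rm tor}$. It is active by Proposition 4.3, so it is a central elementary abelian $p$-subgroup of $U$. Let $Z^-\le U^-$ be its conjugate under any $\mu_x$. Both groups are written additively.

For $z\in Z$ define $f_z:G\to Z$ by
$$f_z(xhy)=h^{-1}z\qquad(x\in U,\ h\in H,\ y\in U^-),$$
and $f_z=0$ off $UHU^-$. The group $G$ acts on such functions by left translation.

**Lemma 7.1.** *Let $\Omega\subset G$ be compact and let $k\ge1$. There is an identity neighbourhood $O\subset G_0$ such that the following holds for all large $n$. If $g=\prod\gamma_iz_i\gamma_i^{-1}$ with $\gamma_i\in\Omega$ and $z_i\in Z_n$, and $f=\sum\gamma_if_{z_i}$, then*
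$$g\gamma\,\omega_{n+k}=\gamma f(\gamma)\,\omega_{n+k}\qquad(\gamma\in\Omega),$$
*and $g$ commutes with $O$ modulo $G_{n+k}$.*

*Proof.* First let $g=z\in Z_n$, and let $\gamma$ range over a compact set. If $\gamma o$ is close enough to $\infty$, then $f_z(\gamma)\in Z_{n+k}$, and $\gamma\omega_{n+k}$ has level at most $n$. The central element $z$ fixes all vertices of level at most $n$, so the formula holds.

Otherwise $\gamma=xhy$ with $x,h,y$ bounded, and
$$\gamma^{-1}z\gamma\,\omega_{n+k}=y^{-1}f_z(\gamma)\omega_{n+k}.$$
The vertex $f_z(\gamma)\omega_{n+k}$ is at bounded distance from $\omega_n$, so $y$ fixes it for large $n$.

Since every $H(j)$ is open, $f_z(\gamma)$ modulo $Z_{n+k}$ is locally constant in $\gamma$, uniformly in $n$ and $z\in Z_n$. The formula for products follows by induction. The same local constancy shows that replacing each $\gamma_i$ by $a\gamma_i$, with $a$ near 1, does not change the action on $G_0\omega_{n+k}$. This is the last assertion. ∎

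For $x\in U$ define $Q(x):Z^-\to Z$ by $Q(x)w=\mu_x^{-1}\cdot w$, with $Q(x)=0$ when $x$ is trivial. Then $Q$ is $H$-equivariant, and
$$v(Q(x)w)=2v(x)+v(w).$$
Put $s_w(x)=Q(x)w$. If $\mu$ swaps $o$ and $\infty$ and $w=\mu\cdot z$, then $s_w$ is the restriction of $\mu f_z$ to $U$, because $x\in U^-\mu_xU^-$.

The group $ZH$ acts on functions $X:U\to Z$ by $(zX)(x)=X(z^{-1}x)$ and $(hX)(x)=hX(h^{-1}\cdot x)$.

Call a map $\delta:Z\to Z$ *tangent* if, for every finite $Y\subset Z$ and every $k$, there are $h\in H$ and an arbitrarily large multiple $r$ of $k!$ such that
$$hy-y\equiv t^r\delta y\pmod{Z_{2r+k}}\qquad(y\in Y).$$

**Proposition 7.2.** *There is $m$ with the following property. For $z\in Z$, $w\in Z^-$ and $h_1,\dots,h_m\in H_1$, the function*
$$X=(h_m-1)\cdots(h_1-1)(z-1)s_w$$
*satisfies $X(xy)=X(x)+\delta y$ for all $x\in U$ and $y\in Z$, where $\delta$ is tangent.*

*Proof.* For $N\ge1$ let $E_N=\{y\in U^-:y\infty\in G_N\infty\}$. This is the stabiliser in $U_1^-$ of the block $G_N\infty$. It is compact, open and $H_0$-invariant, and $t^{\pm1}\cdot E_{N+2}\le E_N$.

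By Proposition 6.1 and averaging, for each $l$ there are infinitely many $n$ with
$$\log[E_n:E_{n+2}]\le8C_0,\qquad\log[E_n:E_{n+l}]\le4C_0l. \tag{7.1}$$
The group $H_1$ acts nilpotently on finite quotients of $E_n$. So (7.1) gives $E_n^{(D)}\le E_{n+2}$ and $E_n^{(D_l)}\le E_{n+l}$, where $D$ depends only on $C_0$, and $D_l$ only on $C_0$ and $l$. Let $m$ and $i$ be given by Lemma 5.2 for $D$, applied to $U^-$ and $t^{-1}$.

Fix $k$ and a finite subset of $U$. Put
$$g_0=[z,t^{-r}\cdot w],\qquad g_j=g_{j-1}^{-1}(h_j\cdot g_{j-1}).$$
Define $y_0\in U^-$ by $y_0\infty=g_0\infty$, and put $y_j=y_{j-1}^{-1}(h_j\cdot y_{j-1})$. All these elements tend to 1 as $r\to\infty$.

Let $N=2r+k'$, where $k'$ is large in terms of $k$ and the finite set. By Lemma 7.1, for large $r$, the elements $g_j$ and $h_{j+1}\cdot g_j$ commute modulo $G_N$ with a fixed identity neighbourhood. By induction on $j$, the ends $g_j\infty$ and $y_j\infty$ therefore lie in the same $G_N$-orbit.

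The key point is that $g_0$ also fixes a large ball about $\omega_{-2r}$. Indeed, $Z_n\le G_n$ for $n\geq0$, so
$$t^r\cdot g_0=[t^r\cdot z,w]\in G_{2r-b},$$
where $b$ depends only on $z$ and $w$. Hence $y_0\in t^{-r}\cdot E_{2r-b}$.

Choose a highly divisible multiple $r_0$ of $i$, and put $l=b+2r_0+k'$. Take a large $n$ satisfying (7.1), and a multiple $r$ of $r_0$ with $n\le2r-b<n+2r_0$. Then
$$y_m\in t^{-r}\cdot E_n^{(m)}\le E_n^{(m+r/i)}\le E_{n+l}\le E_N.$$
So $g_m\in G_Nuh$ for some $u\in U$ and $h\in H$. By Lemma 7.1 and (P), for $x$ in our finite set,
$$u\,(h\cdot x)\in x\,(t^rX(x))\,U_{2r+k}.$$
Comparing $x$ with $xy$, where $y\in Z$ is central, gives
$$hy-y\equiv t^r\big(X(xy)-X(x)\big)\pmod{Z_{2r+k}}.$$
Since $k$ and the finite set were arbitrary, the proposition follows. ∎

## 8. The Hua maps are quadratic on $Z$

**Lemma 8.1.** *For each $x\in U$, the third differences of $z\mapsto Q(xz)$ on $Z$ vanish.*

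*Proof.* Let $\mathcal A$ be the group of functions $X:U\to Z$ such that $X(xy)-X(x)$ is independent of $x$, for each $y\in Z$. Modulo $\mathcal A$, the functions $(z-1)s_w$ span a $ZH$-module $\mathcal N$. By Proposition 7.2, $J^m\mathcal N=0$.

Let $L\le H_1$ be the closed subgroup generated by the $m$-fold commutators and the $p^m$-th powers. It acts trivially on $\mathcal N$. Since $H_1/L$ is locally finite, $L$ acts non-trivially on $Z$ by Lemma 5.1(a). So $Z=\overline{[Z,L]}$ acts trivially on $\mathcal N$.

It follows that
$$\Theta(z_1,z_2,z_3,w)=(z_1-1)(z_2-1)(z_3-1)s_w$$
is a constant function. It is multi-additive and symmetric in the $z_j$, and
$$\Theta(z_1,z_2,hz_3,hw)=\Theta(z_1,z_2,z_3,w)\qquad(h\in L).$$
So we can move powers of the augmentation ideal of $L$ from each $z_j$ onto $w$. The group $L$ has the same rate on $Z$ and $Z^-$, since the $\mu_x$ normalise it. Also $v(\Theta)\ge v(w)$ when all $z_j\in Z_0$. Lemma 5.1(c) therefore gives
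$$v\big(\Theta(t^rz_1,t^rz_2,t^rz_3,w)\big)\ge6r-C.$$
By equivariance and (P), this element equals $t^{2r}(\Theta(z_1,z_2,z_3,w)+o(1))$ as $r\rightsquigarrow\infty$. If $\Theta(z_1,z_2,z_3,w)\neq0$, its valuation is $4r+O(1)$. Hence $\Theta=0$. ∎

Thus $Q(x,y)=Q(x+y)-Q(x)-Q(y)$ is biadditive on $Z$. By (P), as $r\rightsquigarrow\infty$,
$$Q(x)t^{-r}w=t^r(Q(x)w+o(1)),\qquad Q(t^rx)w=t^{2r}(Q(x)w+o(1)).$$

**Lemma 8.2.** *We have $v(Q(x,y)w)\ge v(x)+v(y)+v(w)-C$. As $r\rightsquigarrow\infty$,*
$$Q(x,t^ry)w=t^r(Q(x,y)w+o(1)),$$
*with error uniform relative to $v(x)+v(y)+v(w)$.*

*Proof.* For a continuous tri-additive map $B:Z\times Z\times Z^-\to Z$, put
$$\nu(B)=\inf\big[v(B(x,y)w)-v(x)-v(y)-v(w)\big].$$
Define $\nu_0(B)$ in the same way, with $2\min(v(x),v(y))$ in place of $v(x)+v(y)$. We claim that
$$\nu(hB-B)\ge k\ \text{ for all }h\in H_1\quad\Longrightarrow\quad\nu(B)\ge\min(\nu_0(B),k)-C. \tag{8.1}$$

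Let $H$ act on operators $Z^-\to Z$ by conjugation, and let $c$ be the rate of $Z$. By Lemma 5.1(c), $J^i$ raises operator valuations by at least $ci-C$. Moreover,
$$B(x,(h-1)y)=(h-1)\cdot B(h^{-1}x,y)+B((h^{-1}-1)x,y)-(hB-B)(x,hy).$$
Put $\Lambda_a=J^aZ_j$, where $j$ is arbitrary. Repeated use of this identity expresses $B(\Lambda_0,\Lambda_n)$ through two kinds of terms:

* terms $J^i\cdot B(\Lambda_a,\Lambda_b)$ with $|a-b|\le1$ and $i+a+b=n$;
* terms $J^i\cdot(hB-B)(\Lambda_a,\Lambda_b)$ with $i+a+b=n-1$.

Estimating each term proves (8.1). Taking $B=Q(\cdot,\cdot)$ gives the first assertion.

Define commuting $\nu$-isometries by
$$(\sigma B)(x,y)w=t^{-1}B(x,ty)w,\qquad(\rho B)(x,y)w=t^{-1}B(x,y)t^{-1}w.$$
If $r_k\mid r$, then $\sigma^rQ$ and $\rho^rQ$ are $H_1$-invariant up to an error with $\nu\ge k-C$. Also $\nu_0(\rho^rQ-Q)\ge k$, by (P). So (8.1) gives $\nu(\rho^rQ-Q)\ge k-C$.

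All the maps $\sigma^sQ$ are therefore $t$-invariant, uniformly bounded, and $\rho^{r_k}$-invariant to this accuracy. Up to errors with $\nu_0\ge k-C$, they fall into finitely many classes. Two distinct multiples $s,s'$ of $r_k$ give the same class, and then (8.1) yields $\nu(\sigma^{s-s'}Q-Q)\ge k-C$. The same bound holds for all multiples of $s-s'$. ∎

**Comparing degrees.** These estimates let us linearise identities without scalars. In an identity built from $Q$, substitute $t^ry$ for a variable $y$. The part of degree $d$ in $y$ becomes $t^{dr}(\text{that part}+o(1))$. So the part of lowest degree vanishes identically, then the next one, and so on.

Define $Q^-(w):Z\to Z^-$ symmetrically to $Q$. Since $\mu_{-x}=\mu_x^{-1}$, conjugation gives
$$Q(Q(x)w)=Q(x)Q^-(w)Q(-x)\qquad(x\in Z,\ w\in Z^-). \tag{8.2}$$

**Lemma 8.3.** *$Q(-x)=Q(x)$ on $Z$. Hence $Q(x,x)=2Q(x)$, and $\mu_x^2$ centralises $Z$ and $Z^-$ for $0\neq x\in Z$.*

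*Proof.* We may assume that $p$ is odd. Write $Q=Q_1+Q_2$, where $Q_2(x)=\frac12Q(x,x)$ and $Q_1$ is additive. Both parts raise valuations by at least $2v(x)$. The part of (8.2) that is odd in both variables is
$$Q_1(Q_1(x)w)=Q_1(x)Q_1^-(w)Q_2(x)-Q_2(x)Q_1^-(w)Q_1(x).$$
Replace $x$ by $x+t^rx$. The only changes of valuation below $4r-C$ come from $Q(x,t^rx)$. By Lemma 8.2, twice the right-hand side is zero. So $Q_1(Q_1(x)w)=0$. The kernel of $Q_1$ is closed and $H$-invariant, hence equal to $0$ or $Z$. In either case $Q_1=0$. ∎

## 9. The field

Let $\Gamma\trianglelefteq H$ be generated by the $\mu_x^{-1}\mu_y$ with $x,y\in Z\setminus\{0\}$. It contains an element $t'$ that contracts $Z$. So $Z$ is a finite-dimensional vector space over $\mathbb F_p(\!(t')\!)$, and its closed $\Gamma$-submodules are subspaces. By Clifford's argument, $Z$ is a finite direct sum of simple $\Gamma$-modules that are conjugate under $H$. The same applies to the Pontryagin dual $\widehat{Z^-}$.

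Put $D(x,w)y=Q(x,y)w$. Call an endomorphism $\delta$ of $Z$ *structural* if some endomorphism $\delta^-$ of $Z^-$ satisfies
$$\delta Q(y)=Q(y,\delta y)+Q(y)\delta^-\qquad(y\in Z).$$
Equivalently, $\theta_\delta(y)=Q(y)^{-1}(\delta Q(y)-Q(y,\delta y))$ is independent of $y\ne0$.

Tangent maps are structural. Indeed, the identity $hQ(y)u=Q(hy)hu$ and Lemma 8.2 give $t^r(hu-u)\to\theta_\delta(y)u$, and the left-hand side does not involve $y$. By Proposition 7.2,
$$\text{every element of }J^m\cdot D(z,w)\text{ is structural.} \tag{9.1}$$

**Proposition 9.1.** *The ring $\mathrm{End}_\Gamma(Z)$ of continuous $\Gamma$-endomorphisms is not discrete.*

*Proof.* **Case 1: some $D(z,w)$ is not structural.** For $\delta=D(z,w)$, let $\pi(z,w)$ be the function
$$(y,y',u)\mapsto\theta_\delta(y)u-\theta_\delta(y')u.$$
The map $\pi$ is biadditive, $H$-equivariant and non-zero. By (9.1), $J^m$ kills its values.

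Choose $a\in J^j$ with $a\pi\ne0$ and $j\geq0$ maximal. Evaluating $a\pi$ at a suitable point gives a non-zero continuous biadditive map $\beta:Z\times Z^-\to Z^-$ with $\beta(hz,hw)=\beta(z,w)$ for $h\in H_1$. Its range is unbounded, because $\beta(z,t^rw)=t^r(\beta(z,w)+o(1))$ as $r\rightsquigarrow\infty$. Composing with characters gives non-zero $H_1$-invariant pairings $b:Z\times Z^-\to\mathbb F_p$ that tend to $0$.

Each such $b$ is $\Gamma$-invariant. To see this, put $b_x(y,u)=b(\mu_x\cdot u,\mu_x\cdot y)$ for $0\neq x\in Z$. This is locally constant in $x$, and
$$b(Q(x)u,w)=b_x(Q(x)w,u).$$
Taking second differences gives $b(Q(y,y')u,w)=b_x(Q(y,y')w,u)$ for all $y,y'$ close enough to $0$. The elements $Q(y,y')w$ with $y,y'$ close to $0$ span a dense subgroup of $Z$. This follows from irreducibility, since $Q(\cdot,\cdot)\neq0$ and $Q(t^ry,t^ry')t^{2r}w\to Q(y,y')w$. So $b_x$ is independent of $x$, as required.

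Hence $\mathrm{Hom}_\Gamma(Z,\widehat{Z^-})$ is not discrete. By semisimplicity, neither is $\mathrm{End}_\Gamma(Z)$.

**Case 2: every $D(z,w)$ is structural.** We construct a Moufang set with abelian root group $Z$, following the Jordan-algebra construction of [DW].

Fix $0\ne e\in Z$, and identify $Z^-$ with $Z$ through $Q(e)$. Then $Q(e)=1$, and (8.2) becomes
$$Q(Q(x)w)=Q(x)Q(w)Q(x). \tag{9.2}$$
Put $V(y)=Q(e,y)$, $y^2=Q(y)e$ and $x^{-1}=Q(x)^{-1}x$. A structural $\delta$ satisfies
$$\delta^-=\delta-V(\delta e),\qquad \delta D(x,w)-D(x,w)\delta=D(\delta x,w)+D(x,\delta^-w). \tag{9.3}$$

Write $D(e,e)=2+\varepsilon$. Then $\varepsilon$ is structural, with $\varepsilon^-=\varepsilon$ and $\varepsilon e=0$. We show that $\varepsilon=0$. Fix $y$, and put $n=\varepsilon y$ and $y'=V(y)e=2y+n$.

The part of degree one of (9.2) at $x=e+y$ is
$$Q(w,V(y)w)=V(y)Q(w)+Q(w)V(y). \tag{9.4}$$
So $V(y)$ is structural, with $V(y)^-=-V(y)$. Taking $w=e$ gives $V(n)=0$, so $\varepsilon$ commutes with $V(y)$. Applying (9.3) to $D(e,e)$, first with $\delta=V(y)$ and then with $\delta=D(e,y)$, gives
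$$D(y',e)=D(e,y')=2D(y,e).$$
Thus $D(n,e)=0$. Consequently $\varepsilon(y^2)=Q(y,n)e=0$ and $y'^2=4y^2+n^2$. Also $V(y)y'=D(e,y')y=4y^2$.

The part of degree two of $Q(x^2)=Q(x)^2$ at $x=e+y$ is
$$V(y^2)+Q(y')=V(y)^2+2Q(y).$$
Applied to $e$, this reads $6y^2+n^2=6y^2$. So $Q(n)e=0$, and $n=0$.

Since $e$ was arbitrary, $Q(x,y)x^{-1}=2y$ for all $x\ne0$. It follows that $(x+u)^{-1}=x^{-1}-Q(x)^{-1}u$ to first order in $u$. Comparing degrees gives
$$Q(u,y)x^{-1}=Q(x,y)Q(x)^{-1}u.$$
Taking $x=e$ shows that $V(y)u=Q(u,y)e$ is symmetric in $u$ and $y$. Taking $y=e$ then shows that $V(x^{-1})=V(x)Q(x)^{-1}$.

By (9.2), $Q(x^{-1})=Q(x)^{-1}$ and $Q(x,x^2)=Q(x)V(x^{-1})Q(x)=Q(x)V(x)$. Now (9.4), with $w=y=x$, shows that $V(x)$ commutes with $Q(x)$. Therefore $Q(e+x^{-1})=Q(x)^{-1}Q(e+x)$, and
$$(e+x^{-1})^{-1}+(e+x)^{-1}=Q(e+x)^{-1}(x^2+2x+e)=e.$$
Changing the base point from $e$ to $a$ gives Hua's identity and its companion:
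$$(a^{-1}+x^{-1})^{-1}+Q(a)(a+x)^{-1}=a,$$
$$Q(a^{-1}+x^{-1})=Q(a)^{-1}Q(a+x)Q(x)^{-1}.$$

On $Z\cup\{\infty\}$ let $\alpha_a$ be translation by $a$, and let $\tau x=-x^{-1}$, with $\tau$ swapping $0$ and $\infty$. Hua's identity says that
$$\alpha_a\,(\tau\alpha_{a^{-1}}\tau)\,\alpha_a=Q(a)\tau.$$
Let $A$ be the translation group and put $A'=\tau A\tau$. Since $Q(a)$ normalises $A$, the conjugate of $A'$ by $\alpha_a$ is also a conjugate of $A$ by an element of $A'$. So $A$ and $A'$ are opposite root groups of a Moufang set. The group they generate contains every $Q(a)Q(b)^{-1}$, and hence the image of $\Gamma$.

Shift $v$ so that $v(e)=0$. The companion identity gives
$$v(\tau x-\tau y)=v(x-y)-v(x)-v(y).$$
Thus $\tau$ is an automorphism of the thick, locally finite tree of balls of $Z$. The root groups are closed and abelian.

By [CG, Theorem 1.1], a Moufang set on the boundary of such a tree, with closed abelian root groups, comes from a rank one simple algebraic group over a local field acting on its Bruhat–Tits tree. A maximal split torus supplies a hyperbolic element that is central in the stabiliser of $0$ and $\infty$. This element or its inverse is a contracting automorphism of $Z$ that commutes with $\Gamma$. Its powers tend to $0$ in $\mathrm{End}_\Gamma(Z)$. ∎

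**Proposition 9.2.** *$Z$ is a finite-dimensional vector space over a local field $k$, and $H$ acts $k$-linearly.*

*Proof.* The ring $\mathrm{End}_\Gamma(Z)$ is a product of matrix rings over isomorphic, non-discrete, locally compact division rings. So its centre $k$ is a finite product of local fields [We, Chapter I]. The group $H$ normalises $k$.

Fix $c\in k$ and $0\neq e\in Z$. For $1\neq x\in U$ put $h_x=Q(x)Q(e)^{-1}$ and $c_x=h_xch_x^{-1}\in k$. If $x\in Z$, then $c_x=c$.

Let $x\notin Z$ and $z_1,z_2,z_3\in Z$. Write $z_S$ for the sum of the $z_j$ over $S\subset\{1,2,3\}$. Multiplying the identity of Lemma 8.1 on the right by $Q(e)^{-1}c^n$ gives
$$\sum_S(-1)^{|S|}c_{xz_S}^{\,n}h_{xz_S}=0\qquad(n\ge0).$$
Let $\epsilon$ be a primitive idempotent of $k$. By Vandermonde's determinant, as in Dedekind's lemma, $\epsilon c_x=\epsilon c_{xz_S}$ for some $S\ne\emptyset$.

Now let the $v(z_j)$ be distinct and tend to $-\infty$. As $v(z)\to-\infty$ we have $\mu_{xz}^{-1}\mu_z\to1$, by rescaling, continuity of $\mu$ and normality of the $H(j)$. So $c_{xz_S}\to c$ for $S\neq\emptyset$, and therefore $c_x=c$.

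The elements $\mu_x^{-1}\mu_e$ generate $H$ topologically, so $H$ centralises $k$. By irreducibility $k$ is a field. The dimension of $Z$ is finite because $Z$ is locally compact. ∎

## 10. Proof of the Theorem

Let $M$ be the span of the functions $\gamma f_z$, for $\gamma\in G$ and $z\in Z$. By Proposition 9.2, $\lambda f_z=f_{\lambda z}$ for $\lambda\in k$. So $M$ is a $k$-vector space of continuous functions on which $G$ acts linearly. We show that it is finite-dimensional.

Let $\varpi$ be a uniformiser of $k$. Lemma 5.1(b), applied to $\varpi^jZ_0$, and a comparison of Haar measures give $\kappa>0$ with
$$v(\varpi^jz)=v(z)+\kappa j+O(1).$$

Suppose that $\gamma_1f_{z_1},\dots,\gamma_df_{z_d}$ are linearly independent. For $\lambda\in\mathcal O_k^d$ put
$$g_j(\lambda)=\prod_i\gamma_i\,(\varpi^j\lambda_iz_i)\,\gamma_i^{-1}\in G_{\kappa j-C}.$$
Elements of $M$ are determined by their values on $G_0$, because $G=G_0HU^-$. So if $\lambda\not\equiv\lambda'$ modulo $\varpi^l$, the function $\sum(\lambda_i-\lambda_i')\gamma_if_{z_i}$ takes a value of valuation at most $\kappa l+C$ on $G_0$. Here $C$ is independent of $j$ and $l$.

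By Lemma 7.1, for fixed $l$ and all large $j$, the elements $g_j(\lambda)$ and $g_j(\lambda')$ are then distinct modulo $G_{\kappa(j+l)+C}$. Thus
$$\log[G_{\kappa j-C}:G_{\kappa(j+l)+C}]\ge dl\log p\qquad\text{for all large }j.$$
Averaging over $j$ and using Proposition 6.1 gives $dl\log p\le C_0(\kappa l+C')$. Letting $l\to\infty$ yields $d\log p\le C_0\kappa$.

So $M$ is a finite-dimensional continuous representation of $G$. It is non-trivial, since for $z\neq0$ the zero set of $f_z$ is a non-empty proper subset of $G$. It is therefore faithful, by topological simplicity.

By Caprace–Stulemeijer [CS], a non-discrete, compactly generated, topologically simple, totally disconnected group that is linear over a local field is isomorphic to $\mathbf G(k')$ modulo its centre. Here $\mathbf G$ is simply connected, absolutely simple and isotropic over a local field $k'$. In our case $\mathbf G$ has rank one, since a group of higher rank has property (T) and would fix a point of $T$.

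Finally, $G$ acts properly, type-preservingly and locally 2-transitively on both $T$ and the Bruhat–Tits tree. In each tree the vertices correspond to the maximal compact subgroups of $G$. Two vertices are adjacent exactly when the intersection of their stabilisers is a maximal subgroup of each. So the two trees are equivariantly isomorphic. ∎
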